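# Bramson's theorem for arbitrary initial data: the Fisher–KPP equation in periodic media of any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-time behaviour of all $[0,1]$-valued solutions of the periodic Fisher–KPP equation in $\mathbb R^d$. For every initial datum $u_0$, the front lies where the linearized evolution of a locally averaged $u_0\log(e/u_0)$ is of order $t$. The local profile is an entire solution indexed by an explicit measure, and the entire solutions other than $1$ are homeomorphic to the finite measures on a compact set. In particular, solutions with compactly supported data converge uniformly to minimal-speed pulsating fronts, with a $\frac{d+2}{2}\log t$ delay and a continuous direction-dependent shift.

## 1. Introduction

Consider
$$\partial_tu=Lu+f(x,u),\qquad L=\sum_{i,l}A_{il}(x)\partial_i\partial_l+b(x)\cdot\nabla,\qquad x\in\mathbb R^d,\ d\ge1. \tag{1.1}$$
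All coefficients are $\mathbb Z^d$-periodic, $A\in C^3$ is symmetric and uniformly elliptic, $b\in C^2$, and $f$ and $\mu:=\partial_uf(\cdot,0)$ are $C^1$. We assume that $f(x,0)=f(x,1)=0$, that $f>0$ for $0<u<1$, and that
$$q(x,u):=\mu(x)-f(x,u)/u$$
is nondecreasing in $u$, with $q\le Cu^\alpha$ for some $\alpha\in(0,1]$. An *initial datum* is any measurable $u_0:\mathbb R^d\to[0,1]$.

Suppose particles move with generator $L$ and split, at a positive periodic $C^1$ rate, into $1+\mathsf n$ particles, where $\mathsf n\ge 0$ and $0<\mathbf E\,\mathsf n^{1+\alpha}<\infty$. Then $1-\mathbf E_x\prod_i(1-u_0(X_i(t)))$ solves an equation of this form. For $d=1$ and $L=\frac12\partial_x^2$, this is the branching Brownian motion in a periodic environment of Ren, Song and Yang [17].

### Previous results

*Homogeneous media.* Bramson [3] found the $\frac32\log t$ delay in $d=1$ and located the front for a large class of front-like data. For compactly supported data in $\mathbb R^d$ the delay is $\frac{d+2}2\log t$ (Gärtner [6], Ducrot [5]), and Roquejoffre, Rossi and Roussier-Michon [18] proved convergence with a direction-dependent shift. For indicators of nearly convex sets, Hamel and Rossi [12] proved that limit profiles are one-dimensional and monotone. Hamel and Nadirashvili [10] built entire solutions from measures and conjectured that these are dense among all entire solutions. Guo, Wang and Zhou [9] recently proved this for concave $C^2$ reactions, and represented the critical solutions by measures.

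*Periodic media, $d=1$.* Hamel, Nolen, Roquejoffre and Ryzhik [11] found the logarithmic delay. Lubetzky, Thornett and Zeitouni [14] identified the limiting shift for Heaviside data. Ren, Song and Yang [17] represented pulsating fronts by martingale limits.

*Periodic media, $d\ge2$.* The linear spreading shape is due to Gärtner and Freidlin [7]; see [1] for the particle system. The sharpest result we know is Shabani's [19]. For $L=\Delta$, product-form KPP reactions and compactly supported data, she locates the front up to $O(1)$ along each fixed ray. (She does not need $q$ to be monotone.) On the problem of convergence to pulsating fronts, see [8]. To our knowledge, convergence with a definite shift was open for (1.1).

### New results

Let $\rho_t(x,y)$ be the kernel of $e^{t(L+\mu)}$. Let $\square_y$ be the *cell* $w+[0,1)^d$, $w\in\mathbb Z^d$, that contains $y$, and let $\bar u_0(y)$ be the mean of $u_0$ over $\square_y$. With $0\log(e/0)=0$, define
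$$\mathcal E(t,x)=\frac1t\int\rho_t(x,y)\,u_0(y)\log\frac e{\bar u_0(y)}\,dy .$$

**Theorem 1 (position of the front).** *There is $C$, depending only on the equation, such that $u\le C\mathcal E^{1/2}$ for $t\ge1$. Moreover, for any sequence of initial data, any $t_j\to\infty$ and any $x_j\in\mathbb R^d$,*
$$u_j(t_j,x_j)\to0\iff\mathcal E_j(t_j,x_j)\to0,\qquad u_j(t_j,x_j)\to1\iff\mathcal E_j(t_j,x_j)\to\infty .$$

As far as we know, this is new even for $\partial_tu=\Delta u+u(1-u)$.

For the particle system it gives a universal threshold. *An arbitrary union of cells, which may depend on $t$, is occupied at time $t$ with probability bounded away from $0$ and $1$ exactly when the expected number of particles in it is of order $t$.*

For example, take $\partial_tu=\Delta u+u(1-u)$ and a target at distance $2t+z$. The expected number is of order $t^{-1/2}e^{-z}$ for a half-space, $t^{-d/2}e^{-z}$ for a cell, and $t^{(d-2)/2}e^{-z}$ for the exterior of a centred ball. Equating these with $t$ gives the logarithmic corrections of Bramson, Gärtner and Mallein [15].

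To describe profiles, let $\lambda\in\mathbb R^d$. There are a unique $k(\lambda)$ and a unique positive periodic $\psi_\lambda$ with $\psi_\lambda(0)=1$ such that
$$\varphi_\lambda(t,x)=e^{k(\lambda)t-\lambda\cdot x}\psi_\lambda(x)$$
solves $\partial_t\varphi=(L+\mu)\varphi$. Let $I$ be the Legendre transform of $k$, and put
$$\gamma(\lambda)=k(\lambda)-\lambda\cdot\nabla k(\lambda)=-I(\nabla k(\lambda)),\qquad\Lambda=\{\gamma\ge0\}.$$
The diffeomorphism $\nabla k$ maps $\Lambda$ onto the convex body $W=\{I\le0\}$, the Freidlin–Gärtner shape.

Let $\mathcal U$ be the set of solutions $U:\mathbb R\times\mathbb R^d\to[0,1]$ of (1.1) other than $U\equiv1$, with the locally uniform topology.

**Theorem 2 (all entire solutions).** *There is a homeomorphism $m\mapsto U_m$ from the finite nonnegative measures on $\Lambda$, with the weak topology, onto $\mathcal U$. One has $U_m\to1$ if and only if $m(\Lambda)\to\infty$, and*
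$$U_m(t+\tau,x+w)=U_{e^{k(\lambda)\tau-\lambda\cdot w}m}(t,x)\qquad(\tau\in\mathbb R,\ w\in\mathbb Z^d). \tag{1.2}$$

Put $\Phi_\lambda(\xi,x)=U_{e^{\lambda\cdot x-\xi}\delta_\lambda}(0,x)$. By Theorem 2, $\Phi_\lambda$ is periodic in $x$, tends to $1$ as $\xi\to-\infty$ and to $0$ as $\xi\to+\infty$, and
$$U_{c\delta_\lambda}(t,x)=\Phi_\lambda(\lambda\cdot x-k(\lambda)t-\log c,\,x).$$
For $\lambda\neq0$ this is a pulsating front. For $\lambda\in\partial\Lambda$ it has the minimal speed $\min_{\beta>0}k(\beta\lambda)/|\beta\lambda|$. Since finitely supported measures are dense, Theorem 2 contains the periodic version of the Hamel–Nadirashvili conjecture.

For a solution $u$ and times $s<t$, let $m_{s,t,x}$ be the image of the measure
$$\frac1{t-s}\,\rho_{t-s}(x,y)\,u(s,y)\log\frac e{\bar u(s,y)}\,dy\qquad\text{under}\qquad y\mapsto\nabla I\Big(\frac{x-y}{t-s}\Big).$$

**Theorem 3 (profile).** *Let $u_j$ be solutions with arbitrary data, and let $s_j\to\infty$, $t_j-s_j\to\infty$ and $x_j\in\mathbb Z^d$. Let $m_j$ be the measure $m_{s_j,t_j,x_j}$ of $u_j$. Then $u_j(t_j+\cdot,x_j+\cdot)\to U_m$ locally uniformly if and only if $m_j\to m$ weakly. It tends to $1$ if and only if the mass of $m_j$ tends to infinity. One of these alternatives holds along a subsequence.*

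The times $s_j$ may grow arbitrarily slowly, so only a short initial part of the nonlinear evolution enters.

**Corollary 4.**

**(a)** *Let $u_0$ be compactly supported with $\int u_0>0$. There is a continuous $\Theta:\partial\Lambda\to(0,\infty)$ such that, as $t\to\infty$,*
$$\sup_{x\in\mathbb R^d}\Big|u(t,x)-\Phi_\lambda\Big(tI(x/t)+\tfrac{d+2}2\log t-\log\Theta(\lambda),\,x\Big)\Big|\to0 .$$
*Here $\nabla k(\lambda)$ is a point of $\partial W$ nearest to $x/t$. The function $\Theta$ is the limit of (7.1) as $s\to\infty$.*

**(b)** *Let $u_0=\mathbf 1_{\{\lambda\cdot x\le0\}}$ with $\lambda\in\partial\Lambda$. (Every direction, rational or not, occurs.) There is $\Theta>0$ such that*
$$\sup_x\Big|u(t,x)-\Phi_\lambda\Big(\lambda\cdot x-k(\lambda)t+\tfrac32\log t-\log\Theta,\,x\Big)\Big|\to0 .$$

**(c)** *Let $\mathcal C$ be convex and $B>0$. Suppose that $u_0$ vanishes at distance greater than $B$ from $\mathcal C$, and that $\int_{|z-y|<B}u_0(z)\,dz\ge1/B$ for all $y\in\mathcal C$. Then every limit of $u(t_j+\cdot,x_j+\cdot)$, with $t_j\to\infty$ and $x_j\in\mathbb Z^d$, is $0$, $1$, or a minimal-speed pulsating front.*

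### Method

Following Bramson, we write $u(t,x)$ as an integral over bridges from $x$ to $y$ that are killed where $u$ is not small. For general data the killing region can be very irregular. The main new observation (Section 4) is that, seen from a bridge to a *typical* endpoint $y$, it is nearly a half-space. The bridge starts near the boundary and ends at height $\log(e/\bar u_0(y))$. By a ballot theorem (Section 3), it survives with probability of order $t^{-1}\log(e/\bar u_0(y))$.

The tilted diffusions and their martingale are the $d$-dimensional versions of those in [14, 17]. Section 3 is in the spirit of Denisov and Wachtel [4]. The normalization $\varepsilon\log(1/\varepsilon)$ appears for small multiples of a fixed datum or solution in [16, 9].

## 2. The linear equation

Throughout, $\lambda$ stays in a fixed compact set, and estimates are uniform on it. We write $v=\nabla k(\lambda)$, $\gamma=\gamma(\lambda)$ and $\sigma^2=\lambda\cdot D^2k(\lambda)\lambda$. We use standard parabolic regularity, the parabolic Harnack inequality, and Aronson's bounds [2]:
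$$c\,t^{-d/2}e^{-Ct-C|x-y|^2/t}\le\rho_t(x,y)\le C\,t^{-d/2}e^{Ct-c|x-y|^2/t}. \tag{2.1}$$

**Tilted diffusions.** Let $\varphi^*_\lambda(t,y)=e^{-k(\lambda)t+\lambda\cdot y}\psi^*_\lambda(y)$ be the corresponding solution of the adjoint equation, normalized so that $\pi_\lambda=\psi_\lambda\psi_\lambda^*$ has mean one. The principal eigenvalue is simple, so these objects are analytic in $\lambda$. Also $k(0)\ge\min\mu>0$.

Let $\mathbf P_x$ be the law of the $L$-diffusion $X$. Let $\mathbf P^\lambda_x$ and $\mathbf P^{\lambda*}_y$ be the laws of the periodic diffusions with kernels
$$p_t(x,y)=\rho_t(x,y)\frac{\varphi_\lambda(0,y)}{\varphi_\lambda(t,x)},\qquad p_t^*(y,x)=p_t(x,y)\frac{\pi_\lambda(x)}{\pi_\lambda(y)} .$$
Put $Z_r=X_r-X_0+rv$ under $\mathbf P^\lambda$, and $Z_r=X_r-X_0-rv$ under $\mathbf P^{\lambda*}$.

Let $\chi=\nabla_\lambda\log\psi_\lambda$. Since $\nabla_\lambda\varphi_\lambda$ solves the linear equation,
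$$\mathsf M_r=Z_r-\chi(X_r)+\chi(X_0)$$
is a continuous $\mathbf P^\lambda$-martingale. The bracket of $\theta\cdot\mathsf M$ has the bounded periodic density $2(\theta-\nabla(\theta\cdot\chi))\cdot A(\theta-\nabla(\theta\cdot\chi))$. Differentiating the eigenvalue equation twice shows that the $\pi_\lambda$-mean of this density is $\theta\cdot D^2k\,\theta$. As $\chi$ is periodic, $D^2k>0$. By (2.1), $k$ is superlinear, so $\nabla k$ is a diffeomorphism with inverse $\nabla I$.

There is a similar martingale under $\mathbf P^{\lambda*}$. Under either law, the maximal increments of $Z$ therefore have Gaussian tails, and $Z$ satisfies the invariance principle with covariance $D^2k$. For $\lambda$ bounded away from $0$,
$$\mathbf P\Big(\min_{r\le n}\lambda\cdot\mathsf M_r>-z\Big)\le C(1+z)/\sqrt n\qquad(z\ge0,\ n\ge1). \tag{2.2}$$
Indeed, exponential mixing on the torus and Chebyshev's inequality give $\mathbf P(\langle\lambda\cdot\mathsf M\rangle_n<\sigma^2n/2)\le C/n$. A time change and the reflection principle then give (2.2).

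**Kernel estimates.** The next lemma is known (see [13]); we recall the argument. Let $G_\lambda$ be the centred Gaussian density with covariance $D^2k(\lambda)$.

**Lemma 2.1.** *Put $Z=y-x+tv$. Uniformly in $x,y$ as $t\to\infty$,*
$$\rho_t(x,y)=t^{-d/2}\varphi_\lambda(t,x)\varphi^*_\lambda(0,y)\big[G_\lambda(Z/\sqrt t)+o(1)\big]. \tag{2.3}$$
*For all $t\ge1$ and all $x,y$,*
$$c\,t^{-d/2}e^{\gamma t+\lambda\cdot Z-C|Z|^2/t}\le\rho_t(x,y)\le C\,t^{-d/2}e^{\gamma t+\lambda\cdot Z-c|Z|^2/t}. \tag{2.4}$$

*Proof.* For $\theta\in[-\pi,\pi]^d$, the kernels $\sum_{w\in\mathbb Z^d}p_t(x,y+w)e^{i\theta\cdot(y+w-x)}$ form a semigroup on the torus. For $\theta\ne0$ its time-one operator has $L^\infty$ norm less than one, because $p_1>0$ and the phases differ. So the kernel decays exponentially, uniformly for $\theta$ away from $0$. For small $\theta$, perturbation of the principal eigenvalue shows that the kernel equals
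$$e^{t(k(\lambda-i\theta)-k(\lambda))}\big(\pi_\lambda(y)+O(|\theta|)\big)+O(e^{-ct}).$$
Fourier inversion gives (2.3).

If $|x-y|/t$ is bounded, apply (2.3) with the parameter $\nabla I((x-y)/t)$. This gives $\rho_t(x,y)\asymp t^{-d/2}e^{-tI((x-y)/t)}$, and (2.4) follows by expanding $I$ at $v$. If $|x-y|/t$ is large or $t$ is bounded, (2.4) follows from (2.1). ∎

By (2.1) we can fix $V$ so that $W\subset\{|v|<V\}$ and, for large $t$,
$$\sum_{\square\,\not\subset\,\{|y-x|\le Vt\}}\ \sup_{y\in\square}\rho_t(x,y)\le e^{-t}. \tag{2.5}$$
For $|y-x|\le Vt$, (2.4) shows that bounded changes of $t,x,y$ change $\rho_t(x,y)$ by a bounded factor.

Let $M$ be a nonnegative solution of the linear equation for $t>0$. Harnack's inequality bounds $M(t-r,z)$ by $C\inf_{|z'-z|<1}M(t-r+1,z')$. Propagating to time $t$ with (2.4) gives, for $2\le r\le t-1$,
$$M(t-r,\,x-rv+Z)\le C\,r^{d/2}e^{-\gamma r-\lambda\cdot Z+C|Z|^2/r}\,M(t,x). \tag{2.6}$$

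**Bridges.** Let $\mathbf P^t_{x,y}$ be the bridge of the kernel $\rho$ from $x$ to $y$ in time $t$. We always associate with it
$$v=(x-y)/t,\qquad\lambda=\nabla I(v),\qquad Z_r=X_r-x+rv .$$
Let $n,n'\le t/3$. The first piece of length $n$ and the reversed last piece of length $n'$ have a joint density with respect to $\mathbf P_x^\lambda\otimes\mathbf P_y^{\lambda*}$, namely
$$\Gamma=\frac{p_{t-n-n'}(X_n,X_{t-n'})\,\pi_\lambda(y)}{p_t(x,y)\,\pi_\lambda(X_{t-n'})}\le C. \tag{2.7}$$

Likewise, by (2.4), each half of a bridge of length $\asymp t$ whose endpoints have $|Z|=O(\sqrt t)$ has bounded density with respect to $\mathbf P^\lambda$ or $\mathbf P^{\lambda*}$. Such bridges are therefore tight under diffusive scaling. By (2.3) their limits are Brownian bridges.

## 3. A ballot theorem for soft barriers

Fix $C_0=1+\max\mu$ and $c_0=\frac12\min(1,\min\mu)$. A *potential* is a measurable function $Q(r,Z)\in[0,C_0]$. Put
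$$D_n=\exp\Big(-\int_0^nQ(r,Z_r)\,dr\Big).$$
Let $\ell=\ell(r,Z)$ be an affine *height function*, and write $\ell_r=\ell(r,Z_r)$. Put $\hat r=r$ for a free path, and $\hat r=\min(r,t-r)$ for a bridge. Consider the following conditions, imposed for $\hat r\ge R$ and $|Z|<\hat r^{0.55}$:

- **(A−)** If $\ell<-\hat r^{0.2}$, then $Q\ge c_0$.
- **(A+)** If $\ell>\hat r^{0.2}$, then $Q\le\hat r^{-3}$.

We call $Q$ *$R$-admissible* if both hold. The *strong* versions use $2\hat r^{0.55}$, $\hat r^{0.2}/2$ and $\hat r^{-4}$ instead. We always take $R$ larger than a suitable constant.

**Lemma 3.1.** *Work under $\mathbf P^\lambda_x$ or $\mathbf P_x^{\lambda*}$, with $\lambda$ bounded away from $0$. Let $\ell=a+gr+\lambda\cdot Z$ on $[0,T]$, where $a\ge0$, $|g|\le1$ and $|g|T\le a+\sqrt T$. If $g=0$, we allow $T=\infty$. Put $S_n=\mathbf ED_n$, $h_n=\mathbf E[D_n\ell_n^+]$ and $a_R=a+\sqrt R$.*

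1. *Under (A−), $\ h_n+\sqrt n\,S_n+n^{-1/2}\,\mathbf E[D_n|Z_n|^2]\le Ca_R$ for $1\le n\le T$.*
2. *If $Q$ is $R$-admissible, $\ |h_{n'}-h_n|\le Ca_R\big(n^{-1/4}+(n'/T)^{1/2}\big)$ for $2R\le n\le n'\le T$.*
3. *If $Q$ is $R$-admissible, $\ h_n\ge c\,e^{-C_0R}a_R$ for $2R\le n\le cT$.*

*Proof.* Let $2R\le n\le n'\le\min(2n,T)$ and $\beta=n^{1/4}$. Let $\tau_\pm$ be the first time $r\ge n$ at which $\ell_r\le\pm\beta$.

Outside an event of probability at most $Ce^{-cn^{0.1}}$, two things hold on $[n/2,n']$: we have $|Z_r|<r^{0.55}$, and $\ell$ varies by at most $\beta/2$ on intervals of length $n^{0.2}$. For such paths:

- under (A−), $\tau_-\le n'$ implies $D_{n'}\le e^{-c_0n^{0.2}}$, because of the killing on $[\tau_--n^{0.2},\tau_-]$;
- under (A+), $\tau_+>n'$ implies $D_{n'}\ge(1-n^{-2})D_n$.

On $[n,n']$, $\ell_r-\ell_n$ is a martingale up to an error $O(1+|g|n)$. Optional stopping gives
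$$\mathbf E\big[(\ell_{n'}\mp\beta)\mathbf 1_{\tau_\pm>n'}\mid\mathcal F_n\big]=(\ell_n\mp\beta)^++O(1+|g|n),$$
and (2.2) gives $\mathbf P(\tau_->2n\mid\mathcal F_n)\le C(\ell_n^++\beta+|g|n)/\sqrt n$. Also $\|\ell_{n'}\|_2\le C(a+\sqrt n)$.

Put $\Delta_n=(\beta+|g|n)S_n+(1+a)/n$. Multiplying by $D_n$ and taking expectations, we obtain
$$h_{n'}\le h_n+C\Delta_n,\qquad\sqrt{2n}\,S_{2n}\le C_1(h_n+\Delta_n)\qquad\text{under (A−)}, \tag{3.1}$$
$$h_{n'}\ge h_n-C\Delta_n\qquad\text{under (A+)}. \tag{3.2}$$
The bound on $S_{2n}$ is for $2n\le T$. Since $|g|n\le an/T+n/\sqrt T$,
$$\Delta_n\le C\varepsilon_n(\sqrt n\,S_n+1+a),\qquad\varepsilon_n=n^{-1/4}+(n/T)^{1/2}.$$

Put $J_n=\max(h_n,\sqrt n\,S_n/C_1,1+a)$. By (3.1), $J_{2n}\le(1+C\varepsilon_n)J_n$. The $\varepsilon_n$ have bounded sum along any dyadic sequence in $[1,T]$, and trivially $J_n\le Ca_R$ for $n\le4R$. Hence $J_n\le Ca_R$ for all $n\le T$. As $D$ is nonincreasing, Itô's formula gives $\mathbf E[D_n|\mathsf M_n|^2]\le C\int_0^nS_r\,dr$. This proves (1). Summing (3.1) and (3.2) over dyadic scales proves (2).

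For (3), replace $Q$ by $Q\mathbf 1_{r\ge R}$. This potential is still $R$-admissible, and $D$ changes by a factor of at most $e^{C_0R}$. By the invariance principle, with probability at least $c$ we have $\lambda\cdot Z_r\ge3\sqrt R$ and $|Z_r|\le C\sqrt R$ on $[R,2R]$. On this event $\ell_r\ge a/2+\sqrt R$ on $[R,2R]$. So $h_{2R}\ge ca_R$ for the new potential. Now apply (2), with $R$ large and $n/T$ small. ∎

Let $g\ge0$ and $(g,\lambda)\ne(0,0)$. For a potential that is admissible on $[0,\infty)$ with $\ell=gr+\lambda\cdot Z$, define
$$H(Q)=\begin{cases}g^{-1}\,\mathbf E_x^\lambda D_\infty,&g>0,\\ 2\sigma^{-2}\lim_{n\to\infty}\mathbf E^\lambda_x[D_n\ell_n^+],&g=0.\end{cases} \tag{3.3}$$
Then $0<H(Q)<\infty$. Moreover, for fixed $R,\lambda,g$, uniformly over the potentials,
$$H(Q)-H(Q')\to0\ \text{ as }n\to\infty,\quad\text{if $Q,Q'$ are $R$-admissible and agree for }r\le n. \tag{3.4}$$
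For $g=0$ these facts follow from Lemma 3.1. For $g>0$ they hold because, almost surely, $|Z_r|<r^{0.55}$ and $\ell_r>r^{0.2}$ for all large $r$.

**Proposition 3.2.** *Consider bridges $\mathbf P^t_{x,y}$ with $t$ large and $|x-y|\le Vt$. Let $1\le a\le Ct$, $g=a/t$ and $\ell=gr+\lambda\cdot Z$. Assume $|\lambda|+g\ge c$.*

**(a)** *Under (A−), $\ \mathbf E^t_{x,y}D_t\le CRg$.*

**(b)** *Take a sequence of such bridges with $t\to\infty$, and $R$-admissible potentials with $R$ fixed. Suppose that $x,\lambda,g$ converge, and that the potentials converge locally uniformly to a continuous $Q_\infty$. Then*
$$\liminf g^{-1}\,\mathbf E^t_{x,y}D_t>0 .$$
*If moreover $a\to\infty$ and $Q(t-\cdot,\cdot)\to0$ locally uniformly on $(0,\infty)\times\mathbb R^d$, then*
$$g^{-1}\,\mathbf E^t_{x,y}D_t\to H(Q_\infty),$$
*where $H$ is computed with the limiting values of $x,\lambda,g$.*

*Proof.* Stars denote quantities for the reversed path, whose height function is $a-gr+\lambda\cdot Z$. Put $T=\min(t,g^{-2})$, and note that
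$$T^{-1/2}\min(1,a/\sqrt t)=g. \tag{3.5}$$
If $g$ is small, then $\lambda$ is bounded away from $0$. Lemma 3.1 then applies to the forward path on $[0,T/3]$ and to the reversed path on $[0,t/3]$.

**(a)** The bound is trivial unless $g$ is small. In that case (2.7), Lemma 3.1(1) and (3.5) give $\mathbf E^t_{x,y}D_t\le CS_{T/3}S^*_{t/3}\le CRg$.

**(b)** The limit $Q_\infty$ is $R$-admissible. We distinguish two cases.

*Case $\lim g>0$.* With bridge probability tending to $1$ as $n\to\infty$, uniformly along the sequence, $|Z_r|<\hat r^{0.55}$ whenever $\hat r\ge n$. For large $n$, this and (A+) give $\int_n^{t-n}Q\le n^{-2}$. For fixed $n$, the density (2.7) with $n'=n$ tends to $1$ in probability, by (2.3). Finally $D_n^*\ge e^{-C_0n}$, and $D_n^*\to1$ in probability under the additional hypothesis. Both claims follow.

*Case $g\to0$.* Constants may now depend on $R$. Fix a small $\eta>0$, put $n=\eta T$ and $n'=\eta t$, and let
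$$\mathcal A=\{|Z_n|\le\eta^{1/8}\sqrt T\},\qquad\mathcal B=\{|Z_{t-n'}|\le\eta^{1/8}\sqrt t\}.$$
Under the free laws, Lemma 3.1(1), the bound $\mathbf E|Z_r|^2\le Cr$ and Markov's inequality give
$$\mathbf E[D_n;\mathcal A^c]\le C\eta^{1/4}T^{-1/2},\qquad\mathbf E^*[D^*_{n'};\mathcal B^c]\le C\eta^{1/4}\min(1,a/\sqrt t), \tag{3.6}$$
$$\mathbf E[D_n\ell_n^+;\mathcal A^c]\le C\eta^{1/4},\qquad\mathbf E^*[D^*_{n'}\ell_{t-n'}^+;\mathcal B^c]\le C\eta^{1/4}a. \tag{3.7}$$
Multiply the two bounds in (3.6) by $S^*_{t/3}$ and $S_{T/3}$, respectively. By (2.7) and (3.5), the complement of $\mathcal A\cap\mathcal B$ contributes at most $C\eta^{1/4}g$ to $\mathbf E^t_{x,y}D_t$.

Let $\Pi$ be the conditional expectation of $\exp(-\int_n^{t-n'}Q)$ given the two end pieces. We claim that, for fixed $\eta$ and uniformly on $\mathcal A\cap\mathcal B$,
$$\Pi=1-\exp\Big(-\frac{2\,\ell_n^+\,\ell^+_{t-n'}}{\sigma^2(t-n-n')}\Big)+o(1). \tag{3.8}$$
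It suffices to check this along subsequences on which the rescaled endpoints converge and $g\sqrt t$ converges in $[0,\infty]$.

Suppose first that $g\sqrt t$ is bounded, so that $T\asymp t$. The rescaled height on $[n,t-n']$ converges to a Brownian bridge, whose minimum is almost surely nonzero. By admissibility, $\exp(-\int Q)$ differs from the indicator that $\ell$ stays positive by $o(1)$ in probability. The reflection principle gives (3.8).

Suppose now that $g\sqrt t\to\infty$. Then $T=g^{-2}=o(t)$ and $\ell_{t-n'}/(t-n-n')\sim g$. For fixed $B$, the path on $[n,BT]$ is asymptotically free, by (2.3). There, $\ell_{T\,\cdot}/\sqrt T$ converges to Brownian motion with variance $\sigma^2$ and drift $1$. On $[BT,t-n']$ we have
$$|Z_r|<\min\big(\hat r^{0.55},\,gr/(2|\lambda|)\big)$$
with probability at least $1-C/B-o(1)$. On the first half this is Doob's inequality on dyadic intervals. On the second half it follows from $\sup|Z|=O(\sqrt t)$ in probability. By (A+), the killing on $[BT,t-n']$ is then negligible. The limiting Brownian motion, started at $z$, stays positive forever with probability $1-e^{-2z^+/\sigma^2}$. Taking $z=g\ell_n$ and letting $B\to\infty$ proves (3.8).

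On $\mathcal A\cap\mathcal B$ we have $\ell_n^+\ell^+_{t-n'}/t\le C\eta^{1/8}$, and (2.3) gives $\Gamma=1+O(\eta^{1/8})+o(1)$. The error $o(1)$ in (3.8) contributes $o(S_nS^*_{n'})=o(g)$. Using (3.7), we obtain
$$g^{-1}\mathbf E^t_{x,y}D_t=\frac2{\sigma^2}\,h_n\,\frac{h^*_{n'}}a+O(\eta^{1/8})+o(1).$$
By Lemma 3.1(2) we may replace $n$ and $n'$ by a fixed $n_0\ge2R$, with error $O(n_0^{-1/4}+\eta^{1/2})$. Since $\eta$ is arbitrary,
$$g^{-1}\mathbf E^t_{x,y}D_t=\frac2{\sigma^2}\,h_{n_0}\,\frac{h^*_{n_0}}a+O(n_0^{-1/4})+o(1).$$
Here $h_{n_0}$ converges to the same quantity for $Q_\infty$. By Lemma 3.1(3), $\liminf h^*_{n_0}/a$ has a positive lower bound independent of $n_0$. Under the additional hypothesis, $h^*_{n_0}/a\to1$. Let $n_0\to\infty$. ∎

## 4. Typical endpoints see a flat barrier

Fix an arbitrary datum and put
$$a(y)=\log\frac e{\bar u_0(y)},\qquad N(s,z)=\int\rho_s(z,y)u_0(y)\,dy,\qquad M(s,z)=\int\rho_s(z,y)u_0(y)a(y)\,dy .$$
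Then $u\le N\le M=s\,\mathcal E$, and $\int_\square u_0a\le1$ for every cell.

Fix $(t,x)$ with $t$ large and $t^{-2}\le\mathcal E(t,x)\le t^2$. Put $\zeta=|\log\mathcal E(t,x)|$, and define the probability measure
$$\nu(dy)=\rho_t(x,y)u_0(y)a(y)\,dy\,/\,M(t,x).$$
Call $y$ *regular* if $|y-x|\le Vt$ and $\nu(\square_y)\ge t^{-d-2}$. By (2.5),
$$\nu(y\text{ is not regular})\le Ct^{-2}. \tag{4.1}$$

For regular $y$, let $v,\lambda$ be the parameters of the bridge from $x$ to $y$. Put $a=a(y)$, $g=a/t$ and $\ell=gr+\lambda\cdot Z$. By (2.4), $\nu(\square_y)M(t,x)\asymp ae^{-a}t^{-d/2}e^{\gamma t}$. Hence
$$a=\gamma t+O(\log t). \tag{4.2}$$
Since $\gamma(0)>0$, it follows that $a\le Ct$ and $|\lambda|+g\ge c$, as Proposition 3.2 requires.

Let $K(y)$ be the least integer $K\ge1$ such that
$$\nu\{y':|y'-y|\le t/n\}\ge e^{-K}n^{-d-2}\quad\text{for all integers }n\ge1, \tag{4.3}$$
$$\nu(\square_{y+w})\le e^K(1+|w|)^{d+1}\,\nu(\square_y)\quad\text{for all }w\in\mathbb R^d. \tag{4.4}$$

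**Lemma 4.1.** *The following hold with constants independent of the datum. First,*
$$\nu(y\text{ regular},\ K(y)>K)\le Ce^{-K}. \tag{4.5}$$
*Second, let $y$ be regular and $K=K(y)$. Let $\hat r\ge2$, $|Z|\le2\hat r^{0.55}$ and $z=x-rv+Z$. If $r\le t/2$, then*
$$\Big|\log\frac{M(t-r,z)}{M(t,x)}+\ell\Big|\le K+Cr^{0.1}. \tag{4.6}$$
*If $s=t-r\le t/2$, then*
$$e^{-\ell-Cs^{0.1}}\le N(s,z)\le(1+\ell^+)\,e^{-\ell+K+Cs^{0.1}}. \tag{4.7}$$

*Proof of (4.5).* Cover $\{|y-x|\le Vt\}$ by $Cn^d$ sets of diameter at most $t/n$. Any of them that contains a point violating (4.3) for this $n$ has mass less than $e^{-K}n^{-d-2}$. Summing over these sets and over $n$ gives $Ce^{-K}$.

A cell $\square$ that contains a point violating (4.4) satisfies
$$\nu(\square)\le Ce^{-K}\sum_{\square'}(1+\operatorname{dist}(\square,\square'))^{-d-1}\nu(\square').$$
Summing over $\square$ again gives $Ce^{-K}$.

*Proof of (4.6).* By (4.2), $|g-\gamma|\,\hat r\le C\hat r^{0.1}$. So $\ell=\gamma r+\lambda\cdot Z+O(r^{0.1})$, and the upper bound on $M(t-r,z)$ follows from (2.6).

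For the lower bound, let $|y'-y|\le t/\lceil r\rceil$. The parameters of the bridge to $y'$ satisfy $|v'-v|+|\lambda'-\lambda|\le C/r$, and $|x-z|\le Cr$. Applying (2.4) with $\lambda'$,
$$\frac{\rho_{t-r}(z,y')}{\rho_t(x,y')}\ge c\,e^{-k(\lambda')r+\lambda'\cdot(x-z)-C(1+|Z|)^2/t}\ge e^{-\ell-Cr^{0.1}}.$$
Integrate against $\nu(dy')$ and use (4.3).

*Proof of (4.7).* Now $z=y+sv+Z$ and $\ell=a-\gamma s+\lambda\cdot Z+O(s^{0.1})$. The lower bound follows from (2.4) by integrating over $\square_y$ alone.

If $s\ge\sqrt t$, the upper bound follows from $N\le M$, (2.6) and (4.2), because $M(t,x)\le t^3$ and $\log t\le2\log s$.

Let $s\le\sqrt t$. By (4.4) and (2.4),
$$\bar u_0(y+w)\le C\,a\,e^{K-a}(1+|w|)^{d+1}e^{-\lambda\cdot w+C|w|^2/t}.$$
Applying (2.4) to $\rho_s(z,y+w)$, we get
$$N(s,z)\le C\,a\,e^{K-a+\gamma s-\lambda\cdot Z}\int(1+|w|)^{d+1}e^{C|w|^2/t-c|w-Z|^2/s}\,dw\le a\,e^{-\ell+K+Cs^{0.1}}.$$
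Finally $a\le\ell^++Cs\le Cs(1+\ell^+)$. ∎

Harnack's inequality and (4.7) at time $s+2$ also give
$$N(s,\,y+sv+Z)\le C_{s,Z}\;a\,e^{K-a}, \tag{4.8}$$
where $C_{s,Z}$ is locally bounded on $(0,\infty)\times\mathbb R^d$.

We put $R(y)=\lceil C_2(K(y)+\zeta)^5\rceil$, where the constant $C_2$ is enlarged finitely many times below. For $\hat r\ge R(y)$, the quantity $K+\zeta+C\hat r^{0.1}$ is a small fraction of $\hat r^{0.2}$.

## 5. Proof of Theorem 1

**Step 1: $u\le C\mathcal E^{1/2}$.** Since $u\le\min(1,t\mathcal E)$, we may assume that $t$ is large and $t^{-2}\le\mathcal E(t,x)\le1$. Let $Q$ be the indicator of
$$\{(s,z):s\ge t/2,\ M(s,z)\ge t\}\ \cup\ \{(s,z):s<t/2,\ N(s,z)\ge(1+s)^3\}.$$
Write $Q_r$ for its value at $(t-r,X_r)$, and $D_r=\exp(-\int_0^rQ_{r'}\,dr')$. Because $u\le1$, we have $\partial_tu\le(L+\mu-Q)u+Q$. Therefore
$$u(t,x)\le\mathbf E_x\big[e^{\int_0^t\mu}D_t\,u_0(X_t)\big]+\int_0^t\mathbf E_x\big[e^{\int_0^r\mu}D_rQ_r\big]\,dr. \tag{5.1}$$

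For $r\le t/2$ we have $Q_r\le Q_rM(t-r,X_r)/t$. The process $e^{\int_0^r\mu}M(t-r,X_r)$ is a martingale, and $\int D_rQ_r\,dr\le1$. So these times contribute at most $M(t,x)/t=\mathcal E$.

For $s=t-r<t/2$ we have $Q_r\le(1+s)^{-3}N(s,X_r)$. The integrand in (5.1) is therefore at most $(1+s)^{-3}$ times
$$\mathbf E_x\big[e^{\int_0^t\mu}D_{t-s}\,u_0(X_t)\big]=\mathcal E\int\frac t{a(y)}\,\mathbf E^t_{x,y}[D_{t-s}]\,\nu(dy). \tag{5.2}$$
For regular $y$, the lower bounds in (4.6) and (4.7) show that $Q\mathbf 1_{r\le t-s}$ satisfies (A−) with parameter $\max(R(y),s)$. By Proposition 3.2(a), (4.1) and (4.5), the expression (5.2) is at most $C\mathcal E\,((1+\zeta)^5+s)$. The case $s=0$ bounds the first term of (5.1). Hence
$$u(t,x)\le C\mathcal E(1+\zeta)^5\le C\mathcal E^{1/2}.$$

**Step 2: if $\mathcal E_j(t_j,x_j)\ge\varepsilon>0$, then $\liminf u_j(t_j,x_j)>0$.** In the setting of Section 4, the Feynman–Kac formula reads
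$$u(t,x)=\mathcal E(t,x)\int F\,d\nu,\qquad F(y)=\frac t{a(y)}\,\mathbf E^t_{x,y}D_t, \tag{5.3}$$
where $D$ is now built from
$$Q^u(r,Z)=q(z,u(t-r,z)),\qquad z=x-rv+Z .$$

For regular $y$, the potential $Q^u$ satisfies the strong form of (A+) with parameter $R(y)$. To see this, use $q\le Cu^\alpha$. For $r\le t/2$, combine it with Step 1 and (4.6). For $r\ge t/2$, combine it with $u\le N$ and (4.7). Consequently $Q^u+\min(1,\ell^-)$ is $R(y)$-admissible.

Suppose that $u_j(t_j,x_j)\to0$ along a subsequence. Multiplying the data by constants in $(0,1]$ decreases the solutions and changes $\mathcal E_j$ continuously. So we may assume $\mathcal E_j(t_j,x_j)=\varepsilon$. After lattice translations and a further extraction, $x_j$ converges and $u_j(t_j+\cdot,\cdot)$ converges locally uniformly.

Sample $y_j$ from $\nu_j$ conditioned on the regular set. By (4.5), the pairs $(\lambda(y_j),R(y_j))$ are tight in $\mathbb R^d\times\mathbb N$. By Skorokhod's theorem we may assume, along a subsequence, that they converge almost surely. (Note that $\lambda(y_j)$ determines $y_j$.) In particular $R(y_j)$ is eventually constant. By (4.2), $a(y_j)/t_j$ converges to $\gamma(\lim\lambda(y_j))$.

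Proposition 3.2(b), applied to $Q^{u_j}+\min(1,\ell^-)$, gives $\liminf F_j(y_j)>0$ almost surely. By Fatou's lemma and (5.3), this is a contradiction.

Steps 1 and 2 prove the first equivalence. Step 2 also provides $c,t_1>0$ such that $u\ge c$ wherever $t\ge t_1$ and $\mathcal E\ge1$.

**Step 3: the second equivalence.** We may assume that $x_j\to x$ and $u_j(t_j+\cdot,\cdot)\to U$, an entire solution.

Suppose $\mathcal E_j(t_j,x_j)\to\infty$. By (2.5) and the remark following it, $\mathcal E_j(t_j+\tau,z)\to\infty$ for every $(\tau,z)$. So $U\ge c$ everywhere. Comparison with the equation $\dot w=\min_xf(x,w)$, started in the remote past, gives $U\equiv1$.

Suppose instead that $\mathcal E_j(t_j,x_j)$ is bounded. Apply (2.6) with $\lambda=0$ and $Z=0$, and then Step 1. This gives $U(-r,x-r\nabla k(0))\le\frac12$ for large $r$. By the strong maximum principle, $U(0,x)<1$. ∎

Theorem 1 implies that $q(z,u(s,z))\ge c_0$ as soon as $s$ and $\mathcal E(s,z)$ both exceed a fixed constant. The lower bounds in (4.6) and (4.7) then give the strong form of (A−) for $Q^u$. Thus
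$$Q^u\text{ is strongly $R(y)$-admissible for regular }y. \tag{5.4}$$

## 6. Proof of Theorems 2 and 3

Let $U\in\mathcal U$, $\lambda\in\Lambda$, and let $(t,x)$ be a base point. Consider on $[0,\infty)$ the potential and height function
$$Q(r,Z)=q(z,U(t-r,z)),\quad z=x-rv+Z,\qquad\ell=\gamma r+\lambda\cdot Z .$$
Say that $\lambda$ is *adapted* to $U$ if this potential is strongly admissible, for some $R$, at the base point $(0,0)$.

In that case the potential is $R$-admissible at every base point, with $R\le C(1+|t|+|x|)^5$, where $C$ depends on $U$ and $\lambda$. Indeed, the change of base point shifts $r$, $Z$ and $\ell$ by $O(|t|+|x|)$. Let $H^U_\lambda(t,x)>0$ be the number (3.3) for this potential. By Lemma 3.1(1) it grows at most polynomially in $(t,x)$. The Markov property and dominated convergence give
$$H^U_\lambda(t,x)=\mathbf E_x^\lambda\big[D_n\,H^U_\lambda(t-n,X_n)\big]. \tag{6.1}$$
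When $\gamma=0$ we use here that adding a constant to $\ell_n$ does not change the limit in (3.3), because $S_n\to0$.

Say that a finite measure $m$ on $\Lambda$ *represents* $U$ if $m$-almost every $\lambda$ is adapted to $U$ and
$$U(t,x)=\int\varphi_\lambda(t,x)\,H^U_\lambda(t,x)\,m(d\lambda)\quad\text{for all }(t,x). \tag{6.2}$$

**Proposition 6.1.** *In the setting of Theorem 3, suppose that $u_j(t_j+\cdot,x_j+\cdot)\to U\in\mathcal U$. Then $(m_j)$ is relatively compact, and each of its limit points represents $U$.*

*Proof.* We may take $x_j=0$. Put $T_j=t_j-s_j$, and apply Sections 4 and 5 to the datum $u_j(s_j,\cdot)$ at time $T_j$. The mass of $m_j$ is the corresponding value of $\mathcal E$.

If $U\equiv0$, Theorem 1 gives $m_j\to0$ and we are done. Otherwise $0<U<1$, so the masses are bounded away from $0$ and $\infty$. Tightness follows from (2.5). Pass to a subsequence along which $m_j\to m$.

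We first show that $a(y)\to\infty$ in $\nu_j$-probability. Drop the index $j$, and let $M^\circ$ and $\mathcal E^\circ$ refer to the original datum $u(0,\cdot)$. On a cell where $a\le B$ we have $\bar u(s,\cdot)\ge e^{-B}$. Jensen's inequality and Theorem 1 give
$$\int_\square u(s,y)a(y)\,dy\le Be^B\int_\square u(s,y)^2\,dy\le\frac{C_B}s\int_\square M^\circ(s,y)\,dy .$$
So the regular points with $a\le B$ contribute to $m_j$ a mass of at most
$$C_B\,\frac{M^\circ(t,0)}{s\,T}=C_B\,\mathcal E^\circ(t,0)\Big(\frac1s+\frac1T\Big).$$
This tends to $0$, since $\mathcal E^\circ(t,0)$ is bounded by Theorem 1.

Now couple the endpoints $y_j$ as in Step 2, arranging also that $a(y_j)\to\infty$ almost surely. The limit $\lambda$ of $\lambda(y_j)$ has law $m$, normalized to mass one. It lies in $\Lambda$ by (4.2), and it is adapted to $U$ by (5.4).

By (4.8), the additional hypothesis of Proposition 3.2(b) holds. Hence $F_j(y_j)\to H^U_\lambda(0,0)$ almost surely. The bound $F_j(y)\le CR(y)$ and (4.5) give uniform integrability. Non-regular points contribute $O(1/T_j)$ to $\int F_j\,d\nu_j$, by (4.1). Passing to the limit in (5.3) proves (6.2) at $(0,0)$.

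The same argument applies at the point $(t_j+\tau,z)$. By (2.3), uniformly for $|y|\le VT_j$ and with $\lambda=\nabla I(-y/T_j)$,
$$\rho_{T_j+\tau}(z,y)/\rho_{T_j}(0,y)=\varphi_\lambda(\tau,z)+o(1).$$
Therefore
$$m_{s_j,\,t_j+\tau,\,z}\to\varphi_\lambda(\tau,z)\,m(d\lambda), \tag{6.3}$$
and we obtain (6.2) at $(\tau,z)$. ∎

**Lemma 6.2.** *A measure represents at most one solution, and a solution is represented by at most one measure.*

*Proof.* Suppose $m$ represents both $U$ and $U'$. Their difference solves
$$\partial_t(U-U')=(L+\mu-\kappa)(U-U'),\qquad\kappa=\frac{Uq(\cdot,U)-U'q(\cdot,U')}{U-U'},$$
where we set $\kappa=q(\cdot,U)$ on $\{U=U'\}$. The function $\kappa$ is bounded, and $\kappa\ge q(\cdot,U)$ because $q$ is nondecreasing.

Define $\tilde H_\lambda$ from the potential $\max(q(\cdot,U),q(\cdot,U'))$, which is strongly admissible for $m$-almost every $\lambda$. Then $\tilde H_\lambda\le\min(H_\lambda^U,H_\lambda^{U'})$. With $D$ built from $U$, the Feynman–Kac formula and (6.2) give
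$$(U-U')(t,x)\le\int\varphi_\lambda(t,x)\,\mathbf E_x^\lambda\big[D_n\,(H_\lambda^U-\tilde H_\lambda)(t-n,X_n)\big]\,m(d\lambda).$$
As in (6.1), the expectation equals $H(Q)-H(Q_n)$. Here $Q$ is the potential of $U$, and $Q_n$ switches from $Q$ to the maximum of the two potentials at time $n$. This difference lies in $[0,H^U_\lambda(t,x)]$ and tends to $0$ by (3.4). Dominated convergence gives $U\le U'$. By symmetry, $U=U'$.

Next, let $m$ represent $U$ and let $\theta$ be bounded and continuous. Then
$$\mathbf E_0\big[e^{\int_0^n\mu}D_n\,U(-n,X_n)\,\theta(-X_n/n)\big]=\int\mathbf E_0^\lambda\big[D_n\,H_\lambda^U(-n,X_n)\,\theta(-X_n/n)\big]\,m(d\lambda).$$
By (6.1), the polynomial growth of $H^U_\lambda$ and the Gaussian tails of $Z_n$, the right side converges to
$$\int\theta(\nabla k(\lambda))\,H^U_\lambda(0,0)\,m(d\lambda).$$
The left side depends only on $U$. Since $\nabla k$ is injective and $H^U_\lambda>0$, the solution $U$ determines $m$. ∎

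**Lemma 6.3.** *Every finite sum $m=\sum_ic_i\delta_{\lambda_i}$ with $c_i>0$ and $\gamma_i:=\gamma(\lambda_i)>0$ represents a solution.*

*Proof.* Put $\Psi=\sum_i(c_i/\gamma_i)\varphi_{\lambda_i}$. Let $u_n$ solve (1.1) from the datum $\min(1,\Psi(-n,\cdot))$ at time $-n$. Then $u_n\le\Psi$, and a subsequence converges to an entire solution $U\le\Psi$.

With $v_i=\nabla k(\lambda_i)$ we have $\lambda_l\cdot v_i-k(\lambda_l)\le I(v_i)=-\gamma_i$ for all $l$. Hence
$$\Psi(t-r,\,x-rv_i+o(r))\le e^{-\gamma_ir+o(r)}. \tag{6.4}$$
So $U\in\mathcal U$, and each $\lambda_i$ is adapted to $U$. (Condition (A−) is vacuous for large $R$.) The Feynman–Kac formula, with $D$ built from $u_n$, gives
$$u_n(t,x)=\sum_i\frac{c_i}{\gamma_i}\,\varphi_{\lambda_i}(t,x)\,\mathbf E_x^{\lambda_i}\Big[D_{t+n}\min\big(1,\,1/\Psi(-n,X_{t+n})\big)\Big].$$
By (6.4), the bound $q(\cdot,u_n)\le C\Psi^\alpha$ is integrable along almost every path, and the minimum eventually equals $1$. Dominated convergence gives (6.2). ∎

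**Proof of Theorem 2.** Given $U\in\mathcal U$, apply Proposition 6.1 to $u=U(\cdot-2T,\cdot)$ with $s=T$, $t=2T$, $x=0$ and $T\to\infty$. Denote the associated measures by $m^T[U]$. By Lemma 6.2, $U$ has a unique representing measure $m[U]$, we have $m^T[U]\to m[U]$, and the map $U\mapsto m[U]$ is injective.

Compactify the space of finite measures on $\Lambda$ by one point $\infty$, corresponding to infinite mass, and put $m[1]=\infty$. The extended map is continuous on the compact space $\mathcal U\cup\{1\}$. To see this, let $U_j\to U$ with $U_j\in\mathcal U$. Choose $T_j\ge j$ so that $m^{T_j}[U_j]$ is within $1/j$ of $m[U_j]$ in the bounded-Lipschitz metric. Then $m^{T_j}[U_j]\to m[U]$, by Proposition 6.1 if $U\not\equiv1$ and by Theorem 1 if $U\equiv1$.

The map is therefore a homeomorphism onto a closed set. The set $\{\gamma>0\}$ is dense in $\Lambda$, so Lemma 6.3 shows that the image is dense. Hence the map is onto, and we define $m\mapsto U_m$ as its inverse. The identity (1.2) follows from (6.3). ∎

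**Proof of Theorem 3.** Every subsequence of $u_j(t_j+\cdot,x_j+\cdot)$ has a further subsequence converging to some $U\in\mathcal U\cup\{1\}$. Along it $m_j\to m[U]$, by Proposition 6.1, Lemma 6.2 and Theorem 1. Since $U\mapsto m[U]$ is a bijection, the theorem follows. ∎

## 7. Proof of Corollary 4

**(a)** For fixed $s\ge0$, the function $u(s,\cdot)$ has Gaussian decay. So
$$\Theta_s(\lambda)=G_\lambda(0)\int\varphi^*_\lambda(s,y)\,u(s,y)\log\frac e{\bar u(s,y)}\,dy \tag{7.1}$$
is positive and continuous in $\lambda$.

Put $\xi(t,x)=tI(x/t)+\frac{d+2}2\log t$ and $\lambda'=\nabla I(x/t)$. Lemma 2.1 and dominated convergence give, for fixed $s$ and uniformly in $|x|\le Vt$,
$$e^{\xi(t,x)}\,m_{s,t,x}-\psi_{\lambda'}(x)\,\Theta_s(\lambda')\,\delta_{\lambda'}\to0\qquad(t\to\infty) \tag{7.2}$$
in the bounded-Lipschitz metric. Taking $s=0$, Theorem 1 shows that $u\to0$ exactly when $\xi\to+\infty$, and that $u\to1$ exactly when $\xi\to-\infty$. For $|x|>Vt$, with $V$ large, we have $u\to0$ and $\xi\to+\infty$ directly.

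We claim that $\log\Theta_s$ is uniformly Cauchy on $\partial\Lambda$. Let $s_j,s_j'\to\infty$ and $\lambda_j\in\partial\Lambda$. Since $\nabla I\ne0$ on $\partial W$, for each large $t$ there is a lattice point $x=t\nabla k(\lambda_j)+O(\log t)$ with $|\xi(t,x)|\le C$. Choose such a pair $(t_j,x_j)$, with $t_j\ge2\max(s_j,s_j')$ so large that (7.2) gives
$$\text{mass of }m_{s,t_j,x_j}=(1+o(1))\,e^{-\xi(t_j,x_j)}\,\Theta_s(\lambda_j)\qquad\text{for }s\in\{s_j,s_j'\}.$$
Along a subsequence, $u(t_j+\cdot,x_j+\cdot)$ converges to some $U_m$ with $m\ne0$. By Theorem 3, both masses converge to $m(\Lambda)$. Hence $\Theta_{s_j}(\lambda_j)/\Theta_{s_j'}(\lambda_j)\to1$, which proves the claim. Let $\Theta=\lim_{s\to\infty}\Theta_s$.

Finally, let $x_j\in\mathbb Z^d$, $\xi(t_j,x_j)\to\xi\in\mathbb R$ and $\nabla I(x_j/t_j)\to\lambda$. Then $\lambda\in\partial\Lambda$. If $s_j\to\infty$ slowly enough, (7.2) gives $m_{s_j,t_j,x_j}\to e^{-\xi}\Theta(\lambda)\delta_\lambda$. By Theorem 3, locally uniformly in $z$,
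$$u(t_j,x_j+z)\to\Phi_\lambda(\xi+\lambda\cdot z-\log\Theta(\lambda),\,z).$$
Since $\xi(t_j,x_j+z)\to\xi+\lambda\cdot z$, and $\Phi$ is jointly continuous by Theorem 2, part (a) follows.

**(b)** Now put $\xi(t,x)=\lambda\cdot x-k(\lambda)t+\frac32\log t$. By comparison, $u(t,x+w)\le u(t,x)$ for $w\in\mathbb Z^d$ with $\lambda\cdot w\ge0$. So it suffices to treat bounded $\xi$.

By periodicity, the integral of $\varphi_\lambda^*\,u\log(e/\bar u)$ at time $s$ over the cell $w+[0,1)^d$ has the form $\phi_s(\lambda\cdot w)$. Here $\phi_s\ge0$ is continuous, decays exponentially, and is positive near $-\infty$.

Put $y_0=x-t\nabla k(\lambda)$, so that $\lambda\cdot y_0=O(\log t)$. By Lemma 2.1, for fixed $s$ the measure $m_{s,t,x}$ concentrates at $\lambda$, with mass
$$e^{-\xi}\,\psi_\lambda(x)\;t^{-(d-1)/2}\sum_{w\in\mathbb Z^d}G_\lambda\Big(\frac{w-y_0}{\sqrt t}\Big)\phi_s(\lambda\cdot w)+o(1).$$
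Suppose $\lambda_d\ne0$, and write $w=(w',w_d)$. Then $\sum_{w_d}\phi_s(\lambda\cdot w)$ is a positive, continuous, $\lambda_d$-periodic function of $\lambda\cdot(w',0)$. By Weyl's theorem, its averages over large cubes of $\mathbb Z^{d-1}$ converge to a positive constant, uniformly in the position of the cube. The Gaussian weight varies only on the scale $\sqrt t$, so the normalized sum converges to a constant $\Theta_s>0$.

This is the analogue of (7.2), and the rest of the proof of (a) applies.

**(c)** Suppose the limit is $U_m$ with $m\ne0$. Then $\mathcal E(t_j,x_j)$ is bounded. For $y\in\mathcal C$ with $|y-x_j|\le Vt_j$, (2.4) gives
$$\mathcal E(t_j,x_j)\ge c\,t_j^{-1-d/2}\,e^{-t_jI((x_j-y)/t_j)} .$$
Hence $I\ge-o(1)$ uniformly on the convex set $\mathcal C_j=(x_j-\mathcal C)/t_j$.

Take $s_j=\sqrt{t_j}$. By (2.1), $u(s_j,y)\le\exp(-ct_j^{1.3})$ when $\operatorname{dist}(y,\mathcal C)\ge t_j^{0.9}$. Such points therefore contribute $o(1)$ to $m_j$.

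Let $\lambda,\lambda'\in\operatorname{supp}m$. By Theorem 3, the points $v=\nabla k(\lambda)$ and $v'=\nabla k(\lambda')$ are limits of points of $\mathcal C_j$, and so is their midpoint. Thus $I((v+v')/2)\ge0$, while $I(v),I(v')\le0$. Strict convexity gives $v=v'$ and $I(v)=0$. So $m$ is a point mass on $\partial\Lambda$. ∎
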